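# The Birthday Law for Discretizations of Smooth Expanding Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We round a smooth expanding map of the circle to a grid of $N$ points and iterate the result. After an arbitrarily small $C^\infty$ random perturbation of the map, the transient and the period of a typical grid point have the limit law of a random mapping, on the scale $\sqrt N$ and with an explicit constant. In particular, for a prevalent $C^\infty$ expanding map and most $N$, most orbits have length $\sqrt N$ up to logarithmic factors. The perturbation has far fewer degrees of freedom than an orbit has points. The proof reveals it one digit at a time and follows the merging of orbits through a sequence of time scales.

## 1 Introduction

### 1.1 Statement of the main results

A computer that iterates a chaotic map really iterates a map of a finite set, so every computed orbit ends in a cycle. Since [Ran74] and [Lev82] it has been customary to predict the lengths of these orbits by treating the finite map as random. This gives the square root of the number of states, with the limit laws of [Har60]. See [GOY88] for attractors and [Lan98] for expanding circle maps, the case considered here.

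The rigorous results concern a bounded number of iterations. For generic maps the rounding errors equidistribute, and the preimages of a grid point form a percolated tree [Flo02, Vla15, Gui19]. It follows that there are $o(N)$ periodic points [Gui19]. In [GM22a] the distance between the exact and the computed evolution of Lebesgue measure is found at fixed times, and longer times are studied numerically in [GM22b]. I know of no published proof of the square root law for discretizations of smooth expanding maps.

Let $\mathbb T=\mathbb R/\mathbb Z$ and $E_N=\frac1N\mathbb Z/\mathbb Z$. A $C^2$ map $f:\mathbb T\to\mathbb T$ is *expanding* if $f'>1$. It then has an invariant density $\rho$, and we put
$$
\kappa(f)=\int_{\mathbb T}\ \sum_{\substack{u,u'\in f^{-1}(y)\\ u\ne u'}}\frac{\rho(u)\rho(u')}{f'(u)f'(u')}\,dy,
$$
where the sum is over ordered pairs. The discretization $f_N$ sends $x\in E_N$ to the grid point nearest to $f(x)$. Write $\operatorname{per}(x)$ for the length of the cycle that the orbit of $x$ enters, and $\operatorname{tail}(x)$ for the time it takes to enter it.

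**Theorem 1.1.** *There is a random function $h\in C^\infty(\mathbb T,\mathbb R)$, with compactly supported law, that has the following property. Let $f_0$ be a $C^2$ circle map such that $f=f_0+h$ is almost surely expanding, and let $X$ be an independent uniform point of $E_N$. Then, as $N\to\infty$,*
$$
\sqrt{\kappa(f)/N}\,\big(\operatorname{tail}(X),\ \operatorname{tail}(X)+\operatorname{per}(X)\big)
$$
*converges in law to the density $e^{-t^2/2}\mathbf 1_{\{0<s<t\}}$. The convergence holds jointly with $f$, and the limit is independent of $f$. The law of $h$ can be supported in any given neighbourhood of $0$.*

This is the law for a uniform random mapping of $N/\kappa(f)$ points. The map $f$ is drawn once, is the same for all $N$, and no noise is added to the iteration.

A property is *prevalent* [HSY92] if, for some compactly supported random $h$ and every $f_0$, it holds almost surely for $f_0+h$.

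**Corollary 1.2.** *Let $2\le r\le\infty$. For a prevalent $C^r$ expanding map there is a set of integers $N$ of density one along which all but $o(N)$ points $x\in E_N$ satisfy*
$$
\sqrt N/\log^2N\ \le\ \operatorname{per}(x)\ \le\ \operatorname{tail}(x)+\operatorname{per}(x)\ \le\ \sqrt N\log N .
$$

The difficulty comes from smoothness. At precision $1/N$, a bounded set of $C^r$ maps is described by about $N^{1/r}$ parameters, while an orbit has about $\sqrt N$ points. So the rounding errors along an orbit are far from independent.

We get around this by revealing the parameters digit by digit. At each stage a few roundings are still undecided, and they make the dynamics a Markov chain that forgets its starting point. This loss of memory lets us use each parameter many times.

The principle is that of pseudorandom generators for small space [NZ96]. The closest arguments I know are those for cycle finding with iterated restrictions [CJWW22, LZ23]. There an undecided point jumps to a uniform position, whereas here it can only move by one grid step, so the loss of memory has to be proved. We prove it with independent copies of a walk in a common environment, as for random digraphs in [BCS18].

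### 1.2 Directions for further research

Theorem 1.1 averages over $h$. One expects the same law for a fixed typical $f$ when $N$ is chosen at random, but for fixed $f$ we prove only Corollary 1.2. Our perturbation uses bump functions, so analytic maps and finite-dimensional families remain open. So do hyperbolic attractors in higher dimension.

### 1.3 Outline of the paper

Section 2 constructs the perturbation. Section 3 introduces a sequence of Markov chains and states five estimates for them. The first four are proved for the first chain in Section 4 and for the others in Section 5. The fifth, which identifies $\kappa$, is proved in Section 6. Section 7 proves the main results.

## 2 The perturbation

Fix $k\ge2$. Let $\mathcal E_k$ be the set of maps with $1+1/k\le g'\le k$ and $|g''|\le k$. Put $\lambda=1+1/(2k)$ and $\Lambda=2k$.

We use the following standard facts, which hold uniformly for $g\in\mathcal E_{2k}$ (see [Via97]).

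- The iterates of $g$ have bounded distortion.
- The density $\rho$ is Lipschitz and bounded above and below.
- The transfer operator $\mathcal Lv(y)=\sum_{g(u)=y}v(u)/g'(u)$ satisfies, for some $\vartheta<1$,
$$
\Big\|\mathcal L^nv-\rho\textstyle\int v\Big\|_\infty\le C\vartheta^n\|v\|_{\rm Lip}. \tag{2.1}
$$

Taking $v=1$ shows that $\rho$ and $\kappa$ are Hölder functions of $g$ in the $C^2$ distance.

For $2^j\le N<2^{j+1}$ put
$$
W=\lfloor2^{j/(10k)}\rfloor,\qquad L=\Big\lfloor\frac{\log W}{4\log\Lambda}\Big\rfloor,\qquad \Delta=\frac{10}W,\qquad \Delta'=8\Lambda^L\Delta .
$$
Let $M=\lfloor2^{\mu j}\rfloor$, with $\mu=\mu(k)>0$ so small that $\lambda^{-L}$, $\Delta'$ and $W^{-1/3}$ are at most $M^{-21}$ for large $j$. Finally let $M_0=2^{\eta j}$ and $a=2^{-(1-3\eta)j}$. The number $\eta=\eta(k)>0$ is chosen last and is much smaller than $\mu$.

Take smooth functions $\varphi,\chi$ with values in $[0,1]$. We require that $\varphi$ is supported in $(-1,1)$ and that its integer translates sum to $1$. We require that $\chi$ is supported in $(0,1)$ and equals $1$ on $[\frac14,\frac34]$. Define
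$$
h_j(x)=\frac{V_0+V_1\cos2\pi x+V_2\sin2\pi x}{M_0}
+\sum_{c\in\mathbb Z/W\mathbb Z}\Big(a\,U_{c,0}\,\varphi(Wx-c)+2^{-j-3}\xi_c\,\chi(Wx-c)\Big),
$$
where
$$
\xi_c=U_{c,1}+M_0^{-1}\sum_{i\ge2}M^{2-i}U_{c,i}.
$$
All the variables are independent. The $U_{c,0}$ have the triangular density on $[-1,1]$, and the others are uniform on $[0,1]$. Note that $\|h_j\|_{C^k}\le C2^{-\eta j}$. We call $[c/W,(c+1)/W)$ the *window* $c$.

**Proposition 2.1.** *Let $f_0\in\mathcal E_k$ and $f=f_0+h_j$. For large $j$, uniformly in $f_0$, the distribution function of*
$$
\sqrt{\kappa(f_0)/N}\,\big(\operatorname{tail}(X),\operatorname{tail}(X)+\operatorname{per}(X)\big)
$$
*is within $e^{-c\sqrt{\log N}}$ of the limit in Theorem 1.1, where $c=c(k)>0$.*

Sections 3–7 prove this proposition. We use the following conventions.

- $X\prec Y$ means $X\le N^{C\eta}Y$ for large $N$, where $C$ depends only on $k$.
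- A quantity is *negligible* if it is smaller than every power of $1/N$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.
- *Few* means at most $(\log\log N)^{O(1)}$, and *polylog* means at most $(\log N)^{O(1)}$.
- $\varepsilon$ stands for $e^{-c\sqrt{\log N}}$, where $c>0$ may decrease from line to line.

Condition on $V_0,V_1,V_2$, and add their term to $f_0$. Condition also on $\xi_c$ for the windows within distance $C/W$ of a periodic point of period at most $L$, and add these terms too. There are $O(W^{1/4})$ such windows, and we call them *frozen*. Denote the resulting map by $g\in\mathcal E_{2k}$, and from now on write $\kappa=\kappa(g)=\kappa(f_0)+O(\varepsilon)$.

Let $\mathcal G_0$ be the information used so far. Let $\mathcal G_1$ add all $U_{c,0}$ and $U_{c,1}$, and for $i\ge2$ let $\mathcal G_i$ add all $U_{c,i}$. Define Markov kernels
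$$
K_i(x,y)=\mathbb P(f_N(x)=y\mid\mathcal G_i).
$$

The term containing $\xi_c$ moves $f(x)$ by at most half a grid step. So, given the $U_{c,0}$, a point $x$ in window $c$ has at most two possible images, and it takes the upper one when $\xi_c$ exceeds a threshold $u(x)$. We set $u(x)=\infty$ if there is no choice, and in frozen windows.

Put $p_i=M_0^{-1}M^{1-i}$, and define
$$
v_1(x)=M_0\big(u(x)-U_{c,1}\big),\qquad v_{i+1}(x)=M\big(v_i(x)-U_{c,i+1}\big).
$$
For $i\ge1$, the law $K_i(x,\cdot)$ is a point mass unless $x$ belongs to
$$
S_i=\{x:0<v_i(x)<M/(M-1)\}.
$$
Call $x$ *fair* at level $i$ if $v_i(x)\in[\frac14,\frac34]$. Both its images then have $K_i$-probability at least $1/5$.

Given $\mathcal G_i$, a point of $S_i$ belongs to $S_{i+1}$ with probability at most $2/M$. A fair point is fair at the next level with probability $1/(2M)$.

Our time scales are
$$
T_1=\lceil M_0\rceil\lceil\log N\rceil^{16},\qquad T_i=M\lceil\log N\rceil^4\,T_{i-1},\qquad \theta_i=T_i^2/N .
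$$
Let $I$ be the first index with $\theta_I\ge M^{-8}$. Then $I$ is bounded in terms of $k$, and $\theta_I\prec M^{-6}$.

**Lemma 2.2.** *With probability $1-O(M^{-1})$, every window contains at most $Np_iW^{-1/3}$ points of $S_i$, for every $i\le I$.*

*Proof.* If $x\in S_i$, then $Nf(x)$ is within $p_i$ of $\frac12+\mathbb Z$. Take $x\ne x'$ in one window and condition on everything except $V_0,V_1,V_2$. Through $V_1,V_2$, the variable $N(f(x)-f(x'))$ has density at most $CM_0$ modulo $1$. Given $V_1,V_2$, the variable $Nf(x)$ has bounded density modulo $1$.

Hence the number of points of $S_i$ in a window has second moment $\prec(Np_i/W)^2$. By Markov's inequality and a union bound, the probability of failure is $\prec W^{-1/3}$. ∎

All estimates below are made on this event, and at level $i$ they use only its $\mathcal G_i$-measurable part.

## 3 Walks and their mergers

A *level $i$ walk* is a Markov chain with kernel $K_i$. We allow it a *schedule*, which forces the choice of image at up to $A\sqrt{\log N}$ specified visits to $S_i$. Here $A$ is an arbitrary constant. Different walks are independent given $\mathcal G_i$.

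Call a time $n$ on a path *old* if its point is within $\Delta'$ of an earlier point of the path. A *run* is a maximal interval in the union of the intervals $[n,n+L)$ over old $n$. It is *long* if its length is at least $\tau=\lceil\log N/\log\lambda\rceil+2L$.

A path is *admissible at level $i$* if the following hold.

- It repeats no point.
- No subpath of at most $T_1$ steps has a long run of its own.
- For $l\le i$, every subpath of at most $T_l$ steps has at most $n_l$ points of $S_l$. The $n_l$ are sufficiently large powers of $\log N$.

A walk *dies* when its path stops being admissible. Unless we say otherwise, only visits made before death are counted. Walks of $O(T_i)$ steps therefore have $N^{o(1)}$ schedules.

Two points *interfere* at level $1$ if they are within $\Delta'$. They interfere at level $i\ge2$ if they are equal, or if they are points of $S_{i-1}$ in the same window.

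Write $T=T_i$. A *merger* of walks $\gamma,\gamma'$ is a pair $(s,s')\in[2T,3T)^2$ such that $\gamma_s=\gamma'_{s'}$ and the pasts $\gamma[0,s)$, $\gamma'[0,s')$ are disjoint. It is *dirty* if two points of these pasts lie in $S_i$ and in one window.

For starting points $z,z'$, let $b(z,z')$ be the expected number of mergers given $\mathcal G_i$, without schedules. Let $b^*(z,z')$ be the expected number of dirty mergers, with given schedules.

Let $\mathcal A$ consist of the singletons and of the sets of points of a window whose thresholds lie in an interval. This family has polynomial size and is $\mathcal G_1$-measurable. It contains the intersection of each $S_i$ with each window.

**Proposition 3.1.** *For $1\le i\le I$, the following hold w.o.p., for all starting points and schedules. Probabilities are conditional on $\mathcal G_i$, and "late" means during $[T,8T]$.*

**(P1)** *W.o.p. a walk that survives $T$ steps visits a fair point. W.o.p. the union of two walks of $8T$ steps contains few pairs of distinct points of $S_i$ in a common window.*

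**(P2)** *A walk visits $B\in\mathcal A$ late with probability $\prec T|B|/N+\theta_i$. It dies late with probability $\prec\theta_i$.*

**(P3)** *The probability that a walk visits late a point of $S_i$ in the window of an earlier such point is $\prec\theta_i+M^{-18}$. The probability that it visits late a point interfering with an earlier one is $\prec M^{-6}$.*

**(P4)** *Stop a walk at a specified visit to $S_i$, and continue it in two independent ways for $T$ and $2T$ steps. The probability that this visit occurs in $[T,2T)$, and that the continuations take different first steps and then intersect, is at most $N^{-\eta+o(1)}$.*

**(P5)** *Let $Z,Z'$ be the positions at time $2T$ of two walks from $x,x'$, and set $b=b^*=0$ if either has died. Then*
$$
\mathbb E\,b^*(Z,Z')\le N^{-\eta+o(1)}\theta_i .
$$
*Without schedules,*
$$
\mathbb E\,b(Z,Z')=\theta_i\big(\kappa\,\mathsf s(x)\mathsf s(x')+O(\varepsilon)\big),
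$$
*where $\mathsf s(x)$ is the probability of surviving $2T$ steps from $x$.*

We record two consequences of (P2). A *track* is a path of at most $T$ steps with no point of $S_i$ before its last point. A walk that meets a track follows it to its end or dies. An admissible path of $mT$ steps splits into $m\cdot$polylog tracks. Hence, using Lemma 2.2 for the second bound,
$$
\begin{aligned}
\mathbb P(\text{meet such a path during }[T,7T])&\prec m\theta_i,\\
\mathbb P(\text{visit }S_i\text{ in a given window late})&\prec\theta_i+M^{-20}.
\end{aligned}\tag{3.1}
$$

Also, a track of $\gamma$ carries at most two mergers. Indeed, $\gamma'$ must visit the merger points in reverse order, and after the second one it follows the track to the first and dies. So (3.1) gives the following.

**One-walk principle.** *If an event concerns only one of the two walks and has probability $p$, then the expected number of mergers on this event is $\prec p\,\theta_i$.*

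### Outline of the proof

To prove the estimates at level $i$, we condition on $\mathcal G_{i-1}$ and average over the new variables. We call this law *annealed*. A walk then behaves like a level $i-1$ walk until it needs a variable that has already been used. Over $T_i$ steps this is rare.

To remove the averaging in (P2)–(P4), we run $q$ copies of the walk. We show that each copy gets away from the earlier ones, and then pays the full price of the event. The following lemma finishes the argument.

**Lemma 3.2.** *Let $p\ge1/N$. Suppose that, for every fixed $q$, the annealed probability that $q$ independent copies of an experiment all succeed is at most $(N^{o(1)}p)^q$ plus a negligible term. Then w.o.p. the probability of success given $\mathcal G_i$ is at most $N^{o(1)}p$. Likewise, an event of negligible annealed probability has w.o.p. negligible probability given $\mathcal G_i$.*

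*Proof.* Apply Markov's inequality to the $q$-th power of the conditional probability, and let $q\to\infty$ slowly. ∎

The conclusions can be taken simultaneously over polynomially many choices of points, sets and schedules.

For (P5) we need the annealed merger rate. Let $e=e(z,z')$ be the annealed probability that, within $4T$ steps, one of two walks from $z,z'$ dies or two of their points interfere. The two points may belong to the same walk.

**Lemma 3.3.** *The annealed means satisfy*
$$
\mathbb E\,b^*(z,z')\le\theta_i\big(N^{-\eta+o(1)}+N^{C\eta}e\big),\qquad
\mathbb E\,b(z,z')=\theta_i\big(\kappa+O(\varepsilon+N^{C\eta}e)\big).
$$

At each level we prove (P1)–(P4), then Lemma 3.3, and then (P5).

## 4 The first level

In this section $T=T_1\prec1$ and probabilities are annealed. Points of $S_1$ are called *marks*.

We expose a bounded number of walks in turn, revealing the variables $U_{c,0},U_{c,1}$ on which their steps depend. We now also call a time old if its point is within $\Delta$ of a previously exposed walk. Other times are *new*.

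At a new time all the relevant variables are unrevealed. The step from $x$ to $y$ then has probability
$$
(aN)^{-1}\Big(\psi_x\big((y-g(x))/a\big)+O(N^{-\eta})\Big), \tag{4.1}
$$
and it is impossible if $|y-g(x)|>2a$. Here $\psi_x$ is the density of $\sum_cU_{c,0}\varphi(Wx-c)$. It is bounded and Lipschitz, and it is $O(W)$-Lipschitz in $x$. The point is a mark with probability $O(1/M_0)$, so the error term covers forced steps.

Summing (4.1) over the $x$ near one preimage $u\in g^{-1}(y)$ gives
$$
(1+O(N^{-\eta}))/g'(u). \tag{4.2}
$$

At all times the path is a $2a$-pseudo-orbit of $g$. So it stays within $Ca$ of the $g$-orbit obtained by pulling back its endpoint.

**Lemma 4.1.** *There is $\ell=O(\log N)$, with $\ell\ge\tau$, such that any chain whose steps obey (4.1) satisfies $\mathbb P(x_\ell=y)=(\rho(y)+O(\varepsilon))/N$, from any starting point.*

*Proof.* Let $m=\lceil\sqrt{\log N}\rceil$. For $n\le m$ the chain is within $C\Lambda^na$ of $g^n(x_0)$. On this scale $g$ is affine up to $O(N^{-1-\eta})$, and $\psi_x$ is constant in $x$ up to $O(N^{-\eta})$.

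By induction on $n$, using Riemann sums, $N\,\mathbb P(x_m=\cdot)$ is within $C^mN^{-\eta}/a$ of the density $v$ of
$$
g^m(x_0)+a\sum_{n<m}(g^{m-1-n})'(g^{n+1}x_0)\,\zeta_n .
$$
Here the $\zeta_n$ are independent with densities $\psi_{g^nx_0}$. Put $D=(g^{m-1})'(gx_0)\ge\lambda^{m-1}$. Both functions are supported in an interval of length $CDa$, and $v$ is $C(Da)^{-2}$-Lipschitz.

Now sum backwards from $x_\ell=y$ using (4.2). The paths along a given inverse branch start, at time $m$, within $Ca$ of the corresponding preimage of $y$. Therefore
$$
N\,\mathbb P(x_\ell=y)=\mathcal L^{\ell-m}v(y)+O\big(\varepsilon\,\mathcal L^{\ell-m}\bar v(y)\big),
$$
where $\bar v$ is a tent function of height $1/(Da)$ and width $O(Da)$. Both Lipschitz norms are at most $N^2$, so (2.1) applies. ∎

A *clear stretch* is a sequence of $\ell$ consecutive times that belong to no run. The next lemma controls what happens between clear stretches. The itinerary of a run is a copy of earlier material, so it can be described by a few pointers, as in the parsing of [ZL77].

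**Lemma 4.2.** *Start from any history and count runs from the present time on. Let $n\le\log^3N$.*

*(a) The probability that $m$ runs are completed by time $n$, with no long run, is $\prec NM^{-20m}$.*

*(b) Consider the event that $m$ runs are completed by time $n$, that no long run starts before $n$, and that one of the following happens at time $n$: the walk visits a given point, it repeats a point, or a long run starts. Intersect this with the event that the first $\ell$ times form a clear stretch. The probability is $\prec M^{-20m}/N$. For a uniform starting point and an empty history, the clear stretch is not needed.*

*(c) In the $8T$ steps after a clear stretch, the probability of visiting a given point, repeating a point or having a long run is $\prec1/N$. The probability of an old time is $\prec M^{-20}$. These bounds hold conditionally on the history at the start of the stretch, with the stretch as part of the event.*

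*Proof.* Code $g$ by the Markov partition determined by a fixed point. Assign to a path the word $w$ of the $g$-orbit that shadows it. For a word $w'$, let $|w'|$ be the length of its cylinder.

Fix $w$, the endpoint, and $d$ disjoint intervals $J$ of times. The probability of following such a path, with all times in these intervals new, is at most
$$
(CaN)^{d+1}\prod_J|w_J|. \tag{4.3}
$$
To see this, sum backwards. Inside an interval use (4.2) and bounded distortion. At the end of an interval there are at most $CaN\prec1$ possible positions. The bound remains true when it is summed over all starting points.

We take as intervals the gaps between runs, and the last $L-1$ times of each completed run. These times are all new.

Cover each run by $O(1)$ intervals $[s,s+L)$ with $s$ old, using only the first $\tau$ times of a long run. For each such $s$, specify $s$ and an earlier point near $x_s$. There are $\prec1$ choices.

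Given these choices and the preceding letters, the next $L$ letters have $O(1)$ possibilities. Indeed, cylinders of depth $L$ are much longer than $\Delta'$. So the cylinder at time $s$ is equal or adjacent to that of the earlier point. If that point lies fewer than $L$ steps back, use instead that $x_s$ is within $C\Delta'$ of one of $O(1)$ periodic points determined by the intervening letters.

Now sum (4.3) over words. The letters in each gap contribute $\sum|w_J|=1$. Each completed run contributes a factor $\prec\lambda^{-L}$, which is at most $M^{-20}$. An unfinished run contributes a factor $\prec1$. Summing over the endpoint gives (a).

For (b), the first gap has length at least $\ell$, and its cylinder lies within $Ca$ of the starting point. So this gap contributes $O(a)\prec1/N$ instead of $1$. A uniform starting point gives the factor $1/N$ directly.

It remains to see that $x_n$ has $\prec1$ possible values in each case of (b). This is clear for a given point, or for a point of the history. If $x_n$ repeats a more recent point, it is within $Ca$ of a periodic point determined by the word, up to $O(1)$ choices. If a long run starts at $n$, the pointers determine the next $\tau$ letters, and these determine $x_n$ within $Ca$.

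For (c), consider the last clear stretch before the first occurrence of the event. By (a), w.o.p. it lies at most $\log^3N$ steps back. Apply (b), and sum over the $\prec1$ possible times. An old time starts a run that is either long or completed. For a completed run, sum (b) with $m=1$ over the endpoint. ∎

An *episode* is a period that contains an old time and lies between consecutive clear stretches, or before the first or after the last. By (c), a walk has few episodes w.o.p.

Two distinct nearby grid points have $f$-images further apart than the points themselves, whatever the unrevealed digits are. Thus:
$$
\text{the distance between two nearby paths at distinct points never decreases.} \tag{4.4}
$$

**Lemma 4.3.** *W.o.p. a single walk of $T$ steps has the following properties until it dies.*

1. *It has few runs.*
2. *It has at most $n_1$ marks. It has few marks at old times, and few pairs of marks within $\log^{16}N$ steps of each other.*
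3. *Every $M_0\log^5N$ consecutive steps contain $\log^2N$ fair points.*
4. *Fix a constant $C_0$ and a side. Every $\log^3N$ consecutive steps contain one at which the distance from the walk to each grid point within $C_0/N$ on that side strictly increases.*

*Proof.* A living walk has no long run, so (1) follows from Lemma 4.2(a) and (c).

Given the $U_{c,0}$, there are at most $N2^\tau$ possible paths of $\tau$ steps. Points in distinct windows are marks independently, with probability $O(1/M_0)$ each. So w.o.p. all these paths have marks in few windows.

A path returns to a window within $L$ steps only if that window is frozen. So a path of $\tau$ steps has $O(1)$ marks in each window, and each run contains few marks. At a new time the conditional probability of a mark is $O(1/M_0)$. This proves (2).

By Lemma 4.1, a group of $\ell+1$ steps has conditional probability at least $c$ of containing an old time or of ending in an unfrozen window at a point where $\chi=1$. At a new time such a point is fair with probability at least $c/M_0$. Chernoff's bound and (1) give (3).

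At a new time the fractional part of $Nf(x)$ is almost uniform. With probability at least $c$ it lies close enough to the rounding boundary on the chosen side to give the increase in (4). Apply Chernoff's bound and (1) again. ∎

**Lemma 4.4.** *Expose a walk $\gamma$ and then a walk $\gamma'$, each of $T$ steps. W.o.p. the episodes of $\gamma'$ have total length at most $M_0\log^{15}N$, and the two walks contain few pairs of distinct marks in a common window.*

*Proof.* Call a point of $\gamma$ *ambiguous* if it is within $\Delta'$ of another point of $\gamma$, or is one of the first or last $L$ points. Say that $\gamma'$ is in *contact* when it is within $C_0/N$ of $\gamma$, where $C_0$ is a large constant.

Call a time of $\gamma'$ *exceptional* if it is a time of contact, is old relative to the past of $\gamma'$, or is within $\Delta'$ of an ambiguous point. By Lemma 4.3(1), there are at most $\log^9N$ times of the last two kinds.

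A period of contact runs parallel to $\gamma$. It can start from a new time with conditional probability $O(T/(aN))$ per step. As $T^2/(aN)=N^{-\eta+o(1)}$, this happens few times w.o.p. If it starts from an old time, then expansion shows that this time or the next is exceptional of one of the last two kinds. So there are at most $\log^{10}N$ periods of contact.

By Lemma 4.3(3), $\gamma'$ w.o.p. leaves $\gamma$ within $M_0\log^5N$ steps of joining it. By (4.4) and Lemma 4.3(4), the contact ends within $C_0\log^3N$ further steps.

Consider an interval with no exceptional time. If two old times $n<n'\le n+L$ in it are near $\gamma_m$ and $\gamma_{m'}$, then $\gamma_{m+n'-n}$ is within $\Delta'$ of $\gamma_{m'}$. Hence $m'=m+n'-n$. A long run would thus stay parallel to $\gamma$ for $\tau-L$ steps, which forces contact at its start. So there is no long run, and by Lemma 4.2(a) the interval contains a clear stretch if it has length $\log^3N$.

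This proves the bound on the episodes. It also shows that they contain at most $\log^{16}N$ times spent off $\gamma$.

A mark of $\gamma'$ off $\gamma$, in a window visited by $\gamma$, occurs at an old time. It therefore occurs within $\log^{16}N$ steps of the start of an episode or of a departure from $\gamma$. Departures take place at marks or at the end of $\gamma$. Lemma 4.3(2) now gives the last claim. ∎

**Proof of (P1)–(P4) for $i=1$.** By Lemma 3.2, Lemmas 4.3 and 4.4 hold conditionally on $\mathcal G_1$ for all starting points. Cutting longer walks into pieces of $T$ steps gives (P1).

It also shows that, among $q$ copies of a walk, each copy w.o.p. dies or has a clear stretch before time $T$. Here old times are taken relative to all the earlier copies. After this stretch, Lemma 4.2(c) bounds the conditional probability of each event in (P2) and (P3). For a set $B$ we sum over its points.

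For (P4), each continuation together with the common past is a walk. The probability that either has an old time after the clear stretch, relative to its own past and the earlier copies, is $\prec M^{-20}$. Suppose neither has, and expose the longer continuation first.

By (4.4), the shorter one can first meet it only from a point at distance more than $\Delta$ from everything exposed. By (4.1) this has probability $O(T^2/(aN))=N^{-\eta+o(1)}$. Lemma 3.2 completes the proof. ∎

**Proof of Lemma 3.3 for $i=1$.** Call a merger *tangled* if one past has two points within $\Delta'$, or if the two pasts come within $\Delta$ of each other. Dirty mergers are tangled. Without schedules, untangled mergers have the same mean as for two independent $K_0$-chains, up to a negligible error.

*The $K_0$-chains.* By Lemma 4.1 and (4.2), the mean number of pairs $(s,s')$ at which the chains arrive at one point through different branches is $\theta_1(\kappa+O(\varepsilon))$. We must remove the tangled ones.

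Suppose the two close points belong to one chain, or one of them lies more than $\ell$ steps before the merger. Then Lemma 4.1, applied to the last $\ell$ steps of the appropriate chain, bounds the contribution by $O(e\theta_1)$.

Otherwise the two points are within $Ca$ of preimages of the merger point $y$, of depths $n,n'\le\ell$. We sum backwards by (4.2).

- If $n>L$, the preimages of depth $n$ in a given interval of length $4\Delta$ have total weight $O(\lambda^{-L})$. The case $n'>L$ is the same.
- If $n,n'\le L$, then $n\ne n'$, because distinct preimages of equal depth are at least $\Lambda^{-L}$ apart. So $g^{|n-n'|}y$ is within $\Delta'$ of $y$, which holds for a fraction $O(L\Delta')$ of the points $y$.

These cases contribute $\prec M^{-20}\theta_1$.

*Tangled mergers of the walks.* By the one-walk principle, at a cost $\prec e\theta_1$ we may assume that neither walk has two points within $\Delta'$ during its $4T$ steps. Fix $s$ and expose $\gamma[0,s]$.

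By (4.4), $\gamma'$ has no old time in the $L$ steps before the merger. By Lemma 4.4, it w.o.p. has a clear stretch before the merger. Take the last one.

If an old time precedes this stretch, Lemma 4.2(c) gives a contribution $\prec e/N$. If a run is completed after the stretch, before the merger and before any long run, Lemma 4.2(b) gives $\prec M^{-20}/N$.

In the remaining case, the first old time starts a long run, which begins with contact. By Lemma 4.1 this has probability $O(T^2/N)$. The merger then takes place from a new time, with conditional probability $O(1/(aN))$ for each $(s,s')$. The total is $O(T^4/(aN^2))=N^{-\eta+o(1)}\theta_1$. ∎

## 5 The higher levels

Let $2\le i\le I$. We condition on $\mathcal G_{i-1}$ and assume Proposition 3.1 at level $i-1$. Write
$$
t=T_{i-1},\qquad T=T_i,\qquad S=S_{i-1},\qquad\theta=\theta_{i-1}\le M^{-8}.
$$
A *block* consists of $t$ steps, and *marks* are now points of $S_i$. Exposing a level $i$ walk reveals its path, and $U_{c,i}$ for each window $c$ in which it visits $S$.

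A step from $S$ is an *override* if it is forced or if its window has already been revealed. Every other step is governed by $K_{i-1}$. Record the overrides as a level $i-1$ schedule. We obtain, for any set $\Sigma$ of paths of at most $6t$ steps that are admissible before their last step,
$$
\begin{aligned}
&\mathbb P\big(\text{the next steps form a path in }\Sigma\text{ with }O(\sqrt{\log N})\text{ overrides}\mid\text{history}\big)\\
&\qquad\le N^{o(1)}\max_{\text{schedules}}\mathbb P_{i-1}(\Sigma).
\end{aligned}\tag{5.1}
$$
Here $\mathbb P_{i-1}$ is the law of a level $i-1$ walk from the current point.

Suppose we also require a specified point of the path to be a mark, and its window is not yet revealed. Then (5.1) gains a factor $2/M$. To see this, count the first visit to that window as one more override.

We use the following counting fact repeatedly. Suppose each of $K$ events is decided within a bounded number of blocks of its own block. Suppose it has conditional probability at most $p$ given the history a bounded number of blocks earlier, and $Kp\le N^{-c}$. Then w.o.p. few of the events occur. This follows by splitting the indices into residue classes.

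Call a path $\gamma$ *tame* if every level $i-1$ walk of $6t$ steps, from any point and with any schedule, w.o.p. visits few points of $S\setminus\gamma$ in the windows revealed by $\gamma$.

**Lemma 5.1.** *Consider one walk of at most $M^6$ blocks. W.o.p. all its initial parts are tame, and any $6t$ consecutive steps contain few overrides that are not forced.*

*Proof.* Stop the walk $\gamma$ when some $6t$ consecutive steps first contain more than $(A+1)\sqrt{\log N}$ overrides. Then (5.1) applies to all its segments.

Let $\sigma$ be an independent level $i-1$ walk. By (3.1), each block of $\gamma$ after the first visits $S$ in a window of $\sigma$ with conditional probability $\prec M^{-8}$. We condition here on the history one block earlier. So few blocks do this.

By (5.1) and (P1), each block and $\sigma$ w.o.p. have few pairs of distinct points of $S$ in a common window. Fubini's theorem, Markov's inequality and a union bound now show that w.o.p. all initial parts of the stopped walk are tame.

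A living walk avoids its past. By tameness, (P1) and (5.1), its next $6t$ steps w.o.p. contain few unforced overrides. So w.o.p. the walk is never stopped. ∎

Thus, when a bounded number of walks have been exposed, we may drop the restriction on overrides in (5.1), at a negligible cost. This is valid for paths that avoid the exposed points of $S$, except at their two ends.

Call a block *protected* if the walk avoided the exposed points during the preceding block. Up to and including its next visit to an exposed point, a protected block obeys (P2), (P3) and (3.1) at level $i-1$, conditionally on the history one block earlier.

**Lemma 5.2.** *W.o.p. a single walk of $8T$ steps has few unforced overrides. It has few marks in each block, and at most $n_i$ marks in any $T$ steps. Every $M\log^3N$ consecutive blocks that it survives contain $\log^2N$ fair marks.*

*Proof.* Every block but the first is protected. By (3.1) and (P3), it contains an unforced override with conditional probability $\prec M^{-7}$. So few blocks do, and Lemma 5.1 gives the first claim.

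Every other visit to $S$ is a mark with conditional probability at most $2/M$, and a block has polylog many visits. By (P1), each block w.o.p. contains a fair point of $S$. If its window is unrevealed, this point is a fair mark with probability $1/(2M)$. Apply Chernoff's bound. ∎

The next lemma is the key step. A second walk can leave the first only at a mark, and we must show that it rarely falls straight back.

**Lemma 5.3.** *Expose $\gamma$ and then $\gamma'$, each of $8T$ steps. W.o.p. $\gamma'$ makes few sojourns on $\gamma$, each lasting at most $2Mt\log^3N$ steps. The two walks contain few pairs of distinct marks in a common window.*

*Proof.* At an unforced fair mark, $\gamma'$ leaves $\gamma$ with probability at least $1/5$. So Lemma 5.2 bounds the length of a sojourn.

Let $z$ be a mark in block $m$ of $\gamma$. Run a level $i-1$ walk $\sigma$ from $z$ for $t$ steps, and require its first step to differ from that of $\gamma$. Define the following probabilities, each summed over the schedules of $\sigma$.

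- $\alpha(z)$: the path $\gamma$ up to $z$, followed by $\sigma$, becomes inadmissible at level $i-1$ before $\sigma$ meets the later part of $\gamma$.
- $\beta(z)$: it stays admissible until $\sigma$ meets $\gamma$ after $z$, in block $m$ or $m+1$.
- $\delta_n(z)$, for $n\ge m+2$: $\sigma$ meets block $n$ of $\gamma$.

For $m\ge1$, conditionally on the history at the start of block $m-1$,
$$
\mathbb E\sum_{z\in\text{block }m}\alpha(z)\prec M\theta,\qquad
\mathbb E\sum_{z\in\text{block }m}\beta(z)\le N^{-\eta+o(1)}/M. \tag{5.2}
$$
In the second sum we keep only the marks whose windows are unrevealed at the conditioning time.

The first bound holds because the joined path, taken from the start of block $m-1$, is dominated by level $i-1$ walks with schedules. It must die late or meet the earlier part of $\gamma$. The second bound is (P4), together with the extra factor in (5.1).

Conditionally on the history at the start of block $n-1$, (3.1) applied to block $n$ of $\gamma$ gives
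$$
\mathbb E\sum_z\delta_n(z)\prec\theta. \tag{5.3}
$$

Call a block *bad* in any of the following cases: it is the first block; it has an unforced override; its sum of $\alpha$ or of $\delta$ exceeds $1/M$; its sum of $\beta$ exceeds $N^{-\eta/2}$. By (5.2), (5.3) and Lemma 5.2, w.o.p. few blocks are bad.

Bad blocks contain few marks, and $\gamma'$ repeats no point. So few sojourns start or end in a bad block. At most one ends at the end of $\gamma$.

After any other departure, (5.1) bounds the conditional probability of a return to a good block within $t$ steps by $N^{-\eta/2+o(1)}$. There are polylog many marks, so few such returns occur.

A later return takes place in a protected block, counted from the departure. Each such block returns with conditional probability $\prec M\theta$. So few of these returns occur as well.

Finally, consider the blocks of $\gamma'$ spent off $\gamma$. Few are unprotected. By (3.1), few of the protected ones visit $S$ in a window revealed by $\gamma$. By tameness each does so few times. With Lemma 5.2 this gives the last claim. ∎

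**Proof of (P1)–(P4) for $i\ge2$.** Lemmas 5.2, 5.3 and 3.2 give (P1).

Run $q$ copies of a walk. Since $T\ge Mt\log^4N$, Lemma 5.3 shows that w.o.p. each copy, before time $T$, dies or spends a whole block off all the earlier copies. From then on its blocks are protected until it meets an earlier copy.

Sum over the $\prec M$ remaining blocks. Conditionally on the earlier copies, we get the following bounds.

- Meeting an earlier copy, or dying, has probability $\prec M^2\theta\prec\theta_i$. Indeed, a death is either a death of the last two blocks at level $i-1$, or a visit to the earlier past, or a negligible excess of marks.
- Visiting $B\in\mathcal A$ first has probability $\prec M(t|B|/N+\theta)$.
- Visiting $S$ in a window revealed before the preceding block has probability $\prec M^2(\theta+M^{-20})$.
- Repeating a window within two consecutive blocks has probability $\prec M(\theta+M^{-18})$. If the repeat must occur at marks, the extra factor in (5.1) removes the factor $M$.

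Lemma 3.2 now gives (P2) and (P3).

For (P4), each continuation together with the common past is a walk. The bounds just listed let us discard, at a cost $\prec M^{-6}$, the cases where either one dies, meets an earlier copy or uses a revealed window. Here "revealed" refers to its own past and the earlier copies.

Expose the longer continuation first. The shorter one meets it in a protected block with probability $\prec\theta_i$. It meets it within $t$ steps with probability at most $N^{-\eta+o(1)}$, by (5.2) and (5.3) summed over the blocks. Those two bounds remain valid here because the blocks involved avoid the earlier copies. Apply Lemma 3.2. ∎

**Proof of Lemma 3.3 for $i\ge2$.** Call a merger *tangled* if the two pasts together contain two points of $S$ in one window. Dirty mergers are tangled. Fix the blocks $m,m'$ in which $\gamma,\gamma'$ merge.

Suppose first that both points occur after the starts of blocks $m-2$ and $m'-2$ of their walks. Expose the walks up to the starts of blocks $m-4$ and $m'-4$. The remaining pieces avoid each other and the exposed paths until they merge. By tameness, (P1) and (5.1), they are jointly dominated by two level $i-1$ walks with schedules. So (P5) bounds this case by $N^{-\eta+o(1)}\theta$.

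Suppose next that one point is on $\gamma$ before block $m-2$, and the other is on $\gamma'$. Split $\gamma'$ into level $i-1$ tracks, and sum over the polylog many tracks of block $m'$ on which the merger may lie. Expose $\gamma'$ up to the start of this track, and $\gamma$ up to the start of block $m-1$.

The interference has already occurred at this stage, which has probability at most $e$. The walk $\gamma$ must still meet the track during block $m$, avoiding the exposed points of $S$. So this case contributes $\prec e\theta$. The case with the roles exchanged is symmetric. If both points are on one walk, expose that walk up to the track, and apply (3.1) to the other.

There are $(T/t)^2=\theta_i/\theta$ pairs of blocks. Summing over them bounds the mean number of tangled mergers, and hence $\mathbb E\,b^*$, as required.

Now take no schedules. Up to a negligible error, untangled mergers have the same mean as for two $K_{i-1}$-chains. The probability $e$ is also the same, since the laws agree until the first interference.

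Apply (P5) to these chains, starting from blocks $m-4$ and $m'-4$. It counts a mean of $\theta(\kappa+O(\varepsilon+e))$ local mergers in the pair $(m,m')$. Every untangled merger is among them.

Conversely, consider a local merger that is not an untangled merger of the whole chains. There are three possibilities.

- It is dirty at level $i-1$.
- One of the chains has died or interfered with itself.
- The chains interfere at a point that lies before block $m-2$ or $m'-2$.

The first possibility contributes at most $N^{-\eta+o(1)}\theta$ by (P5). The other two contribute $\prec e\theta$ by the conditioning just used. Summing over $(m,m')$ proves the lemma. ∎

## 6 The merger rate

It remains to remove the averaging from Lemma 3.3. The variables used in the first steps from $x$ have a large influence on the walk. We therefore first sample many positions at time $2T$, and then prove concentration for the average over the sample.

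We use the following consequence of [BBLM05, Theorem 2]. Let $Y$ be a function of independent variables, and let $Y^{(c)}$ be obtained by resampling the $c$-th variable. Then, for $q\ge2$,
$$
\|Y-\mathbb EY\|_q\le C\sqrt q\,\Big\|\Big(\sum_c(Y-Y^{(c)})^2\Big)^{1/2}\Big\|_q. \tag{6.1}
$$

**Proof of (P5).** Let $1\le i\le I$. The new variable with index $c$ is $U_{c,i}$, or the pair $(U_{c,0},U_{c,1})$ if $i=1$. A walk *uses* $c$ if it visits a point whose step depends on this variable.

By (P2), a walk uses a given $c$ late with probability $\prec M^{-6}$. A walk of $8T$ steps uses $\prec M$ indices. It interferes with a given such walk during $[T,7T]$ with probability $\prec M^{-5}$.

Take $Q=M^2$ walks of $2T$ steps from $x$, and $Q$ from $x'$. Let their endpoints be $z_m$ and $z'_n$, and let $\mathcal R$ be the set of indices they use. Put
$$
Y=Q^{-2}\sum_{m,n}b(z_m,z'_n),
$$
omitting the walks that died. Since $b\prec\theta_i$, Hoeffding's inequality gives w.o.p.
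$$
|Y-\mathbb E[b(Z,Z')\mid\mathcal G_i]|\prec\theta_i/M .
$$
The surviving fractions of the two samples are w.o.p. within $N^{o(1)}/M$ of $\mathsf s(x)$ and $\mathsf s(x')$.

Start new walks from the surviving endpoints. We claim that w.o.p. the following hold, with probabilities conditional on $\mathcal G_i$ and the samples.

(a) For each $c$, let $w_c$ be the sum over all endpoints of the probability of using $c$, divided by $Q$. Then $w_c\prec M^{-2}$.

(b) Take the probability that, within $4T$ steps, one of the two new walks dies, or uses $\mathcal R$, or two of their points interfere. Its average over $(m,n)$ is $\prec M^{-1}$.

To prove this, note that a sample followed by its new walk is a single walk, whose new part is late. So the variables averaged in (a) are independent, lie in $[0,1]$, and have mean $\prec M^{-6}$. Chernoff's bound gives (a).

In (b), consider first death, interference between points of the new walks, and the use of an index from a walk's own sample. These have mean probability $\prec M^{-5}$ by (P2) and (P3), and Hoeffding's inequality applies.

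For indices used by the other samples, order all the samples. Treat the earlier and the later ones separately, exposing the samples in increasing and in decreasing order. Each conditional mean is $\prec QM^{-5}=M^{-3}$. Azuma's inequality completes the proof of (b).

Now condition on $\mathcal G_{i-1}$, the samples, and the variables indexed by $\mathcal R$. The remaining variables are independent and have their original laws.

Resampling $c\notin\mathcal R$ affects only pairs of walks of which one uses $c$. The probability of using $c$ does not depend on that variable. By the one-walk principle, w.o.p.
$$
|Y-Y^{(c)}|\prec\theta_iw_c .
$$
Also $\sum_cw_c\prec M$, so (a) gives $\sum_cw_c^2\prec M^{-1}$. Apply (6.1) with $q$ arbitrarily large. It shows that w.o.p. $Y$ differs from its conditional mean by $\prec\theta_iM^{-1/2}$.

Until the new walks use $\mathcal R$, their conditional law is their annealed law. So, by (b), the average of $e(z_m,z'_n)$ is $\prec M^{-1}$. By (b) and the one-walk principle, the conditional mean of $Y$ differs by $\prec\theta_i/M$ from the average of the annealed means of $b(z_m,z'_n)$.

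Lemma 3.3 now gives the formula for $b$, provided $\eta$ is small enough. The same argument, with schedules, gives the bound for $b^*$. A union bound over starting points and schedules proves (P5). ∎

This completes the proof of Proposition 3.1.

## 7 Proofs of the main results

We first show that at level $I$ the walk can be identified with the orbit.

**Lemma 7.1.** *With probability $1-O(N^{-c})$, a level $I$ walk from a uniform point survives $T_I$ steps, and does not visit two points of $S_I$ in one window before its death or time $\sqrt N\log N$.*

*Proof.* We claim that, for each $i$, the probability that a level $i$ walk from a uniform point dies, or repeats a window on $S_i$, within $T_i$ steps is $\prec M^{-6}$. For $i=1$ this follows from Lemma 4.2(b) and (c). For $i\ge2$, the annealed walk is a level $i-1$ walk until it repeats a window on $S_{i-1}$. The first block is covered by the induction hypothesis, and the others by (P2), (P3) and (3.1).

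Now use Section 5 with $i=I$. The walk has $K\prec\theta_{I-1}^{-1/2}\prec M^5$ blocks, so Lemma 5.1 applies. A window is repeated on $S_{I-1}$ within two consecutive blocks with total probability
$$
\prec M^{-6}+K(\theta_{I-1}+M^{-18})\prec M^{-4}.
$$

The expected number of other repeats is $\prec K^2(\theta_{I-1}+M^{-20})\prec1$. So the expected number of marks is $\prec K/M$. By (3.1), the probability of returning to the window of one of them is
$$
\prec(K/M)\,K\,(\theta_{I-1}+M^{-20})\prec M^{-1}. \qquad ∎
$$

Given $\mathcal G_I$, the values of $f_N$ at points of $S_I$ in distinct windows are independent. So the orbit of $X$ and the walk can be coupled to agree up to the death of the walk or time $\sqrt N\log N$, with probability $1-O(N^{-c})$.

**Proof of Proposition 2.1.** Condition on $\mathcal G_I$. Write $T=T_I$, $\theta=\theta_I$ and $K=\lceil\sqrt N\log N/T\rceil$. Then $K^2\theta=O(\log^2N)$ and $K\ge M^2$.

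Blocks now have $T$ steps. Let $\gamma$ be the $K_I$-chain from a uniform point, and let $\zeta$ be its death time.

By (P2) and (3.1), the probability that $\gamma$ dies in block $n\ge1$ is $\prec K\theta$. The probability that it does so in any way other than by returning to one of the blocks $5,\dots,n-6$ is $\prec\theta$. The sum of the latter over $n\le K$ is $O(N^{-c})$.

*Counting mergers.* Fix $x$, and let $\sigma$ be an independent chain of $5T$ steps from $x$. It will stand for the continuation of $\gamma$ from time $(n-4)T$.

For $m\ge5$, let $Y_m(x)$ be the mean number, given $\gamma$, of the mergers counted in (P5) between $\sigma$ and the part of $\gamma$ that starts at time $(m-4)T$. These mergers lie in block $m$ of $\gamma$. We have $Y_m(x)\prec\theta$, and
$$
\mathbb E\big[Y_m(x)\mid\gamma[0,(m-4)T]\big]=\theta\big(\kappa\,\mathsf s(x)\,\mathsf s(\gamma_{(m-4)T})+O(\varepsilon)\big).
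$$

Apply Azuma's inequality on residue classes of $m$. W.o.p., for all $x$ and all intervals $J$, the sum $\sum_{m\in J}Y_m(x)$ is within $N^{C\eta}\theta\sqrt K$ of the sum of these conditional means. This holds for all $x$, so we may take $x=\gamma_{(n-4)T}$.

By (P2), for $m\ge1$ the mean of $(1-\mathsf s(\gamma_{mT}))\mathbf 1_{\{\zeta>mT\}}$ is $\prec\theta$. So the factors $\mathsf s$ may be replaced by $1$.

*Removing spurious mergers.* If $\gamma$ dies in block $n$ by returning to block $m\in[5,n-6]$, this return is one of the mergers just counted. We show that the other counted mergers, on the event $\zeta>(n-4)T$, have total mean $O(N^{-c})$ over all $m,n$.

First suppose $\zeta<(n-1)T$. By (3.1), applied from time $(n-1)T$, the mean number of mergers in block $n$ is then $\prec K\theta$. Summing over $n$ gives $\prec K\theta$.

Otherwise $\zeta$ falls after time $3T$ of $\sigma$ and before the merger. There are three cases.

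1. The chain $\sigma$ dies by itself. For fixed $x$, the contribution of block $m$ has conditional mean $\prec\theta^2$, by the one-walk principle.
2. The chain $\sigma$ meets two blocks of $\gamma$ that are at least two apart. Charge this to the later block. The probability that $\sigma$ meets an earlier block is $\prec K\theta$, so the conditional mean is $\prec K\theta^2$.
3. The chain $\gamma$ meets a track of $\sigma$ in block $m$, and within $2T$ steps visits an earlier point of $\sigma$. The first event has conditional probability $\prec\theta$. The second has mean probability $\prec\theta$ over $\sigma$, because $\sigma$ up to that track, followed by the next steps of $\gamma$, is a walk that dies late.

In each case the contribution of one block, given $\gamma$, is $\prec\theta$. Azuma's inequality and a union bound over $x$ apply again. They bound the sum over blocks by $\prec K^2\theta^2+\theta\sqrt K$ w.o.p. Summing over $n\le K$ gives $\prec K^{-1/2}$, as required.

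*Conclusion.* For any intervals $J_n\subset[0,n)$, we have shown that
$$
\mathbb P\big(\zeta\text{ lies in block }n\text{ and is a return to a block in }J_n\big)
=\kappa\theta\,|J_n|\,\mathbb P(\zeta\ge nT)+r_n,
$$
where $\sum_{n\le K}|r_n|=O(\varepsilon)$ after averaging over $\mathcal G_I$. We used Lemma 7.1 for the first block, and the bound $\prec K\theta$ to replace $(n-4)T$ by $nT$.

Taking $J_n=[0,n)$ and solving the recursion gives
$$
\mathbb P(\zeta\ge nT)=e^{-\kappa\theta n^2/2}+O(\varepsilon).
$$
General $J_n$ then give the joint distribution function of $\zeta$ and of the time at which the repeated point was first visited. It has the density $e^{-t^2/2}\mathbf 1_{\{0<s<t\}}$ in units of $\sqrt{N/\kappa}$, up to an error $O(\varepsilon)$. Under the coupling with the orbit, these two times are $\operatorname{tail}(X)+\operatorname{per}(X)$ and $\operatorname{tail}(X)$. ∎

**Proof of Theorem 1.1.** Choose $j_2<j_3<\cdots$ so that, for $j\ge j_k$, the construction with parameter $k$ has the following properties.

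- $\|h_j\|_{C^k}\le2^{-k}j^{-2}$.
- The error in Proposition 2.1 is at most $j^{-3}$.
- $j^{-1/10}\le\kappa\le j^{1/10}$ on $\mathcal E_k$.

For $j_k\le j<j_{k+1}$, use the parameter $k$. Let $h=\sum_{j\ge j_2}h_j$, with independent terms. The series converges in $C^\infty$, uniformly in the random variables, so the law of $h$ has compact support. Taking $j_2$ large makes $h$ as small as we wish.

Given $N\in[2^j,2^{j+1})$, condition on all the terms other than $h_j$. If $f$ is expanding, then for all large $j$ the map $f-h_j$ belongs to the class $\mathcal E_k$ used at scale $j$. Moreover $\kappa(f-h_j)\to\kappa(f)$.

Proposition 2.1 gives the limit law conditionally on $f-h_j$. Since $h_j\to0$, the convergence holds jointly with $f$ and the limit is independent of $f$. ∎

**Proof of Corollary 1.2.** Fix any $f_0$ and use the same $h$. Restrict to the event that $f-h_j$ belongs to the class used at scale $j$.

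By Proposition 2.1, on this event a uniform point violates the stated bounds with probability $O(j^{-1.9})$. By Markov's inequality, the proportion of violating points exceeds $j^{-1/4}$ with probability $O(j^{-1.6})$. By Markov's inequality again, this happens for more than a fraction $j^{-1/4}$ of the $N\in[2^j,2^{j+1})$ with probability $O(j^{-1.3})$.

These probabilities are summable. The Borel–Cantelli lemma gives the conclusion almost surely on the event that $f_0+h$ is expanding. ∎
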